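# Amenable actions of nonpositively curved groups are hyperfinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be a hyperbolic group, a CAT(0) group, or a discrete subgroup of $GL_d(\mathbb R)$. We prove that every topologically amenable action of Γ on a σ-compact Polish space has a hyperfinite orbit equivalence relation. This applies to $SL_d(\mathbb Z)$ acting on the flag variety and to every cocompactly cubulated group acting on its Roller boundary. For free actions, the result also holds for mapping class groups. The proof also shows that a CAT(0) group has finite asymptotic dimension if and only if it is exact.

## 1. Introduction

A countable Borel equivalence relation is *hyperfinite* if it is an increasing union of Borel equivalence relations with finite classes. It is *measure-hyperfinite* if, for every Borel probability measure, it is hyperfinite on a conull set. Whether the two notions coincide is a central open problem.

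The natural test cases are amenable actions. A continuous action of a countable group Γ on a Polish space $X$ is *topologically amenable* if, for all finite $S\subset\Gamma$, compact $K\subset X$ and $\theta>0$, there is a continuous map $\nu:X\to\operatorname{Prob}(\Gamma)$ with
$$\|\nu(gx)-g\nu(x)\|_1<\theta\qquad(g\in S,\ x\in K).$$
This holds exactly when the orbit relation is measure-hyperfinite and all stabilizers are amenable [CFW; FKSV, Appendix A].

### Previous results

* **Hyperbolic groups.** The action on the Gromov boundary is hyperfinite. This is due to Dougherty–Jackson–Kechris [DJK] for free groups, to Huang–Sabok–Shinko [HSS] for cubulated hyperbolic groups, and to Marquis–Sabok [MS] in general. Naryshkin–Vaccaro [NV1] showed that it has finite Borel asymptotic dimension.
* **Beyond hyperbolicity.** Oyakawa proved hyperfiniteness on the Roller boundary for virtually special actions [Oy1]. Using work of Shinko–Weilacher–Yu [SWY], he also treated geometric, and more generally acylindrical, actions on products of uniformly locally finite trees [Oy2].
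* **Arbitrary amenable actions.** Naryshkin–Vaccaro [NV2] proved that free amenable actions of virtually free groups on σ-compact Polish spaces are hyperfinite. Their proof relies on treeability.

### New results

A *CAT(0) group* is a group acting properly and cocompactly by isometries on a finite-dimensional proper CAT(0) space.

**Theorem A.** *Let Γ be a hyperbolic group, a CAT(0) group, or a group with a homomorphism to some $GL_d(\mathbb R)$ having finite kernel and discrete image. Then every topologically amenable action of Γ on a σ-compact Polish space has a hyperfinite orbit relation.*

The action need not be free. So measure-hyperfiniteness implies hyperfiniteness for all continuous actions of these groups on σ-compact Polish spaces with amenable stabilizers.

**Corollary B.** *The following actions are hyperfinite.*

1. *Any discrete subgroup of a connected semisimple Lie group $G$ with finite centre, acting on the Furstenberg boundary $G/P$. An example is $SL_d(\mathbb Z)$ acting on complete flags in $\mathbb R^d$.*
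2. *Any group acting properly and cocompactly on a CAT(0) cube complex, acting on the Roller boundary.*
3. *Any group acting properly and cocompactly on a locally finite building, acting on its combinatorial boundary.*

Indeed, the actions on $G/P$, on the Roller compactification and on the combinatorial compactification are topologically amenable, by [BO, Theorem 5.4.1], [GN] and [Léc] respectively. For $SL_2(\mathbb Z)$, part 1 is in [JKL]. I know of no earlier proof for $d\ge3$.

Theorem A follows from a dimension bound. Let Γ act freely and in a Borel way on a standard Borel space $X$. Fix a proper length function on Γ. Put $\rho(x,gx)=|g|$, and $\rho=\infty$ between different orbits. Given a Borel set $A\subset X$, write
$$B(x,r)=\{y\in A:\rho(x,y)\le r\}.$$
Following the u-amenability of [NV2], call $A$ *uniformly amenable* if for all $r,\theta>0$ there are $s$ and a Borel assignment $\mu_x\in\operatorname{Prob}(B(x,s))$, $x\in A$, with
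$$\|\mu_x-\mu_y\|_1\le\theta\quad\text{whenever }\rho(x,y)\le r.$$

**Theorem C.** *Let Γ be a countable group such that either*

* *(i) Γ acts properly by isometries on a finite-dimensional proper CAT(0) space whose full isometry group acts cocompactly, or*
* *(ii) Γ is hierarchically hyperbolic, for example a hyperbolic group or the mapping class group of a finite-type surface.*

*Then there is $k$ with the following property. For every free Borel action of Γ, every uniformly amenable set $A$ and every $r$, there is a Borel equivalence relation on $A$ whose classes have uniformly bounded ρ-diameter, such that each ball $B(x,r)$ meets at most $k$ classes.*

In the language of [CJMST], $(A,\rho)$ has Borel asymptotic dimension less than $k$. The statement does not depend on the length function. In (i), Γ itself need not act cocompactly.

**Corollary D.** *Let Γ be as in Theorem C.*

1. *Every free topologically amenable action of Γ on a σ-compact Polish space is hyperfinite.*
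2. *Every free topologically amenable action of Γ on the Cantor set has finite dynamic asymptotic dimension in the sense of [GWY].*
3. *In case (i), Γ has finite asymptotic dimension if and only if it is exact.*

Whether all CAT(0) groups have finite asymptotic dimension is open [BCGO, §5]. Part 3 reduces that problem to exactness. We do not prove exactness, nor do we settle the general measure-hyperfiniteness problem.

### Method

Each orbit carries a copy of the CAT(0) space. We use amenability to move the orbit inside this copy so that every large ball lands near a Euclidean convex set (§3). This is a uniform, finite-scale version of the dimension induction of Adams–Ballmann [AB] and Caprace–Lytchak [CL]. We then extract slowly varying flats (§4).

Flats are doubling, and the space of flats is finite-dimensional. A covering lemma (§2) turns these two facts into the required partition. It is inspired by the long thin covers of [BLR, KR, Bar] and by the separation of scales in [CJMST].

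## 2. Setup and a covering lemma

Let Γ act isometrically and metrically properly on a metric space $(Y,d)$ with base point $o$. Use the length function $|g|=\lceil d(o,go)\rceil+1$ for $g\ne1$. Through §5, fix a free Borel action on $X$ and a uniformly amenable set $A$.

Each orbit $\mathcal O$ has its own copy $(\mathcal O\times Y)/\Gamma$ of $Y$. Each $x\in\mathcal O$ gives an isometric *chart* $y\mapsto[x,y]$ onto this copy. The points $o_x=[x,o]$ satisfy $d(o_x,o_y)\le\rho(x,y)$. We denote all these copies by $Y$.

Consider an assignment to each $x\in A$ of an object, such as a point of $Y$, a function on $Y$, or a measure on the orbit. Call it *simple* if it takes finitely many values, each on a Borel set, when read in the chart at $x$. Here the orbit is identified with Γ by $g\mapsto gx$. We use three observations throughout.

* By rounding, the measures $\mu_x$ may be taken simple.
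* Suppose an object at $x$ must be chosen using finitely many simple assignments on a ball of fixed radius about $x$. Only finitely many patterns occur, so the choice can be made simple.
* For each $s$ there is a finite Borel colouring that is injective on balls of radius $s$ [KST]. So tie-breaking, greedy colourings and maximal separated sets at a bounded scale can be made simple.

All choices below are of these kinds, which takes care of measurability.

Let Φ be a simple assignment of points of $Y$ on a Borel set $A'\subset A$. Put $\delta(x,y)=d(\Phi x,\Phi y)$ on each orbit. Since $d(\Phi x,o_x)$ is bounded, a bound on δ gives a bound on ρ.

Fix $R$, and suppose that every $R/2$-separated subset of a $21R$-ball in $Y$ has at most $m$ points. Choose a maximal $R/2$-separated subset of $(A',\delta)$ and assign each point to a nearest member of it. This partitions $A'$ into *cells* of δ-diameter at most $R$. Colour the cells greedily with $1,\dots,m$ so that distinct cells of the same colour are more than $20R$ apart. **The number $m$ depends only on $Y$ and $R$, and not on Φ.**

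Let τ be a nonnegative symmetric function on pairs of points of $A'$ in the same orbit. Assume that it vanishes on the diagonal, that it is simple on balls of each fixed radius, and that for some $\lambda\ge1$,
$$\tau(x,z)\le\lambda\max\{\tau(x,y),\tau(y,z)\}\quad\text{whenever }\operatorname{diam}_\delta\{x,y,z\}\le20R.\tag{1}$$
For two sets, δ and τ denote the minimum over pairs of points.

**Lemma 1.** *Put $M=\lambda^{4m}$. Let $a_0,\dots,a_m$ and $b_1,\dots,b_{m+1}$ be positive, with $a_i\ge Mb_{i+1}$ for $0\le i\le m$ and $b_i\ge a_i$ for $1\le i\le m$. Assume:*

* *(a) If $\rho(x,y)\le r$, then $\delta(x,y)\le R$ and $\tau(x,y)\le b_{m+1}$.*
* *(b) Each cell of colour $i$ is partitioned, in a simple way, into pieces of τ-diameter at most $b_i$. Each piece has one of $N$ types. Distinct pieces $P,P'$ of the same type in that cell satisfy $\tau(P,P')>a_i$.*
* *(c) For each $x$, among any $K+1$ points $y$ with $\delta(x,y)\le4R$ and $\tau(x,y)\le a_0$, two are at δ-distance at most $R$.*

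*Then $A'$ has a simple partition into uniformly ρ-bounded classes such that each $B(x,r)$, $x\in A'$, meets at most $NK$ classes.*

*Proof.* Treat each type separately, and process its pieces in increasing order of colour. Let $P$ have colour $i$. Suppose there is a piece $P'$ of smaller colour with
$$\tau(P,P')\le a_i\quad\text{and}\quad\delta(P,\operatorname{root}(P'))\le R.$$
Then choose one such $P'$ as the *parent* of $P$, and give $P$ the same root. Otherwise $P$ is its own root. A class is the union of all pieces with a given root. Every point of a class is within δ-distance $3R$ of every point of its root, so the classes are uniformly bounded.

Suppose $B(x,r)$ meets $K+1$ classes of one type. They lie within δ-distance $7R$ of $x$, so (1) applies to all the points below. In particular, a chain of at most $4m$ steps, each of τ-size at most $b$, has its endpoints within τ-distance $Mb$.

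Take one of these classes, with root of colour $j$, and take $i\ge j$. Step from $x$ into the class, and follow parents until a piece of colour at most $i$ is first reached. This shows:

(∗) There is a chain of at most $2m$ steps, each of τ-size at most $b_{i+1}$, from $x$ to a piece of that class of colour at most $i$.

Taking $i=j$, we see that each root contains a point $y$ with $\tau(x,y)\le a_0$ and $\delta(x,y)\le4R$. By (c), two distinct roots $P,P_0$ satisfy $\delta(P,P_0)\le R$. Name them so that the colour $i$ of $P$ is at least that of $P_0$.

Apply (∗) with this $i$ to both classes. We obtain a piece $P'$ with root $P_0$ and colour at most $i$ such that $\tau(P,P')\le Mb_{i+1}\le a_i$. If the colour of $P'$ is less than $i$, then $P$ would have received a parent. If it equals $i$, then $P$ and $P'$ are distinct pieces of one cell, contradicting (b). ∎

## 3. Flattening

In §§3–4, $Y$ is as in Theorem C(i) and has dimension at most $n$, where $n\ge1$. The dimension of a CAT(0) space is the supremum of the covering dimensions of its compact subsets. We use the following standard facts.

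* Ultralimits of complete CAT(0) spaces of dimension at most $j$ have dimension at most $j$ [Lyt, Lemma 11.1]. Also $\dim(\mathbb R\times Z)=1+\dim Z$.
* Let $h:Y\to\mathbb R$ be convex and Lipschitz, and let $T>0$. The function $h+d(y,\cdot)^2/2T$ has a unique minimizer $J_h(y)$, and $J_h$ is 1-Lipschitz [Bač, §2.2]. At any point $q$, this function exceeds its minimum by at least $d(q,J_hy)^2/2T$.

Adding the last inequality for two functions $h,h'$ gives
$$d(J_hy,J_{h'}y)\le T\operatorname{Lip}(h-h').\tag{2}$$

**Lemma 2.** *Let $Z$ be a complete CAT(0) space of dimension at most $j$, where $j\ge1$. Let $b$ be the distance to a point or a Busemann function. If $b$ is affine on a nonempty convex set $C$, then $C$ embeds isometrically in $\mathbb R\times Z'$ for some complete CAT(0) space $Z'$ of dimension at most $j-1$.*

*Proof.* If $b=d(\cdot,z)$, the CAT(0) midpoint inequality gives $d(p,q)\le|b(p)-b(q)|$ on $C$. So $b$ embeds $C$ in $\mathbb R$.

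Now let $b$ be a Busemann function of $\xi$, and let $\gamma_p$ be the ray from $p$ to $\xi$. For $p,q\in C$ put
$$d'(p,q)^2=d(p,q)^2-(b(p)-b(q))^2.$$
Since $b$ is affine on $[p,q]$, the first variation formula shows that the angles of the triangle $p,q,\xi$ at $p$ and $q$ sum to $\pi$. So this triangle is a flat, possibly degenerate, half-strip [BH, II.9.3]. Hence, for large $l$,
$$d\big(\gamma_p(l+b(p)-t),\ \gamma_q(l+b(q)-t')\big)^2=(t-t')^2+d'(p,q)^2.\tag{3}$$

Thus $d'$ is a pseudometric. It inherits the midpoint inequality from $d$, because $b$ is affine. So the completion $Z'$ of its metric quotient is CAT(0), and $p\mapsto(b(p),p)$ embeds $C$ in $\mathbb R\times Z'$. Letting $l\to\infty$ in (3) embeds $\mathbb R\times Z'$ in an ultralimit of pointed copies of $Z$. Therefore $\dim Z'\le j-1$. ∎

For $0\le j\le n$, let $\mathcal F_j$ be the family of nonempty closed convex subsets of $Y$ that embed isometrically in $\mathbb R^{n-j}\times Z$ for some complete CAT(0) space $Z$ of dimension at most $j$. The members of $\mathcal F_0$ are isometric to convex subsets of $\mathbb R^n$.

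**Proposition 3.** *For each $0\le j\le n$ and all $D,\varepsilon>0$, there is a simple assignment of points Φ such that, for every $x\in A$:*

1. *$d(\Phi u,\Phi v)\le\rho(u,v)+\varepsilon$ for all $u,v\in B(x,D)$;*
2. *$\Phi(B(x,D))$ lies in the ε-neighbourhood of a member of $\mathcal F_j$.*

*Proof.* For $j=n$, take $\Phi x=o_x$. Assume the statement for some $j\ge1$, and fix $D$ and ε. For each large integer $T$ we construct an assignment $\Psi_T$. We show that one of these works for $j-1$. Implicit constants may depend on $D$ but not on $T$.

**Construction.** Put $L=T^2$. Choose simple $\mu_x\in\operatorname{Prob}(B(x,s))$ with $\|\mu_x-\mu_u\|_1\le T^{-4}$ for $u\in B(x,D)$. Take Φ from the induction hypothesis, with radius $s+D$ and error $1/(L+1)$.

For each $c\in A$, choose $C_c\in\mathcal F_j$ whose $1/(L+1)$-neighbourhood contains $\Phi(B(c,s+D))$. Choose an embedding $C_c\to\mathbb R^{n-j}\times Z_c$, with second coordinate $\pi_c$, and any point $z_c\in Z_c$. The function $g_c=d(\pi_c(\cdot),z_c)$ is convex and 1-Lipschitz on $C_c$. Define
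$$f_c(p)=\min_{q\in C_c}\big(g_c(q)+L\,d(p,q)\big),\qquad h_x=\sum_c\mu_x(c)f_c,\qquad\Psi_T(x)=J_{h_x}(\Phi x).$$
Each $f_c$ is $L$-Lipschitz. It is convex because the metric of $Y$ is jointly convex.

Fix $x$. For $u\in B(x,D)$, write $y_u=\Phi u$ and $p_u=J_{h_x}(y_u)$. By (2),
$$d(\Psi_Tu,p_u)\le1/T.\tag{4}$$
As $J_{h_x}$ is 1-Lipschitz, property 1 holds for large $T$. Let $H$ be the convex hull of the points $p_u$. Its diameter is at most $2D+1$.

**The hull is close to most $C_c$.** Let $\mu_x(c)>0$, and choose $q_0\in C_c$ within $1/(L+1)$ of $y_u$. Then
$$f_c(y_u)\le g_c(q_0)+\tfrac L{L+1},\qquad f_c(p_u)\ge g_c(q_0)-d(p_u,q_0)+(L-1)\,d(p_u,C_c).$$
With $t=d(p_u,y_u)$, minimality gives $h_x(p_u)-h_x(y_u)\le-t^2/2T$. Therefore
$$(L-1)\sum_c\mu_x(c)\,d(p_u,C_c)\le1+t-t^2/2T\le1+T/2.$$
The function $d(\cdot,C_c)$ is convex and $|B(x,D)|$ is bounded, so
$$\sum_c\mu_x(c)\sup_{a\in H}d(a,C_c)=O(1/T).\tag{5}$$

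**The function $h_x$ is almost affine on the hull.** Every $a\in H$ admits a probability vector α such that $f(a)\le\sum_u\alpha_uf(p_u)$ for all convex $f$. Indeed, the points with this property form a convex set containing all $p_u$. Compare each $p_u$ with $a$ in the definition of $J_{h_x}$, and use the convexity of $d(y_u,\cdot)^2$:
$$
\begin{aligned}
0\le\sum_u\alpha_uh_x(p_u)-h_x(a)
&\le\frac1{2T}\sum_{u,v}\alpha_u\alpha_v\big(d(y_u,p_v)^2-d(y_u,p_u)^2\big)\\
&\le\frac1{4T}\sum_{u,v}\alpha_u\alpha_v\big(d(y_u,y_v)^2+d(p_u,p_v)^2\big)=O(1/T).
\end{aligned}
$$
For the second line we symmetrized in $u,v$. We then used that, in a CAT(0) quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides.

Write
$$\operatorname{Def}f(a,a')=\tfrac12\big(f(a)+f(a')\big)-f(\operatorname{mid}(a,a')).$$
If $a,a'$ admit the vectors $\alpha,\alpha'$, then their midpoint admits $(\alpha+\alpha')/2$. Hence
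$$\sum_c\mu_x(c)\operatorname{Def}f_c(a,a')=O(1/T)\qquad(a,a'\in H).\tag{6}$$
All terms in this sum are nonnegative.

Let $q,q'\in C_c$ attain the minima defining $f_c(a)$ and $f_c(a')$. Comparing $q$ with the nearest point of $C_c$ to $a$ gives the first inequality below. Testing $f_c(\operatorname{mid}(a,a'))$ at $\operatorname{mid}(q,q')$ gives the second.
$$d(a,q)\le\tfrac{L+1}{L-1}\,d(a,C_c),\qquad0\le\operatorname{Def}g_c(q,q')\le\operatorname{Def}f_c(a,a').\tag{7}$$

**Passing to the limit.** Suppose that, for every large $T$, property 2 for $j-1$ fails at some point $x_T$. Let $H_T$ be the corresponding hull. After applying isometries of $Y$ and passing to a subsequence, $H_T$ converges in the Hausdorff metric to a compact convex set $H_\infty$. By (4), we reach a contradiction once we show that $H_\infty\in\mathcal F_{j-1}$.

Choose finite nets $N_T\subset H_T$ whose mesh tends to zero so slowly that $|N_T|^2/T\to0$. By (5) and (6), there are $c=c_T$ with
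$$\sup_{a\in H_T}d(a,C_c)+\sum_{a,a'\in N_T}\operatorname{Def}f_c(a,a')\longrightarrow0.$$
So every point of $H_\infty$ is a limit of points of $C_{c_T}$. Take base points in $C_{c_T}$ converging to a point of $H_\infty$. The ultralimit of the chosen embeddings then gives an isometric embedding $H_\infty\to\mathbb R^{n-j}\times Z$ with $\dim Z\le j$. Let π be its second coordinate.

Normalized to vanish at the base points, the functions $d(\cdot,z_{c_T})$ converge to a function $b$ on $Z$. Up to a constant, $b$ is the distance to a point or a Busemann function. By (7), $b\circ\pi$ is affine on $H_\infty$. The map π sends geodesics to constant-speed geodesics, so $\pi(H_\infty)$ is convex and $b$ is affine on it. Lemma 2 now gives $H_\infty\in\mathcal F_{j-1}$. ∎

## 4. Flats, and the CAT(0) case of Theorem C

A *flat* is an isometric copy of $\mathbb R^l$ in $Y$, where $0\le l\le n$. Given an assignment of pointed flats $p_x\in F_x$, define
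$$\tau(x,x')=\sup_{y\in Y}\big|d(y,F_x)-d(y,F_{x'})\big|\,\big(e^{-d(y,p_x)}+e^{-d(y,p_{x'})}\big).\tag{8}$$
With $\delta(x,x')=d(p_x,p_{x'})$, this satisfies (1) for $\lambda=2e^{20R}$.

**Proposition 4.** *There is $C_0=C_0(n)$ with the following property. For all $r\ge1$ and $\eta>0$, there are a simple partition $A=A_0\sqcup\dots\sqcup A_n$ and a simple assignment of pointed flats such that*
$$d(p_x,p_{x'})\le C_0r\quad\text{and}\quad\tau(x,x')\le\eta$$
*whenever $x,x'$ lie in the same $A_i$ and $\rho(x,x')\le r$.*

*Proof.* Implicit constants now depend only on $n$. Write $\mathbb B(t)$ for the closed Euclidean ball of radius $t$ about the origin. Let $Q$ be large compared with $r$, and put
$$L=Q^{2n+1},\qquad\kappa=(1+r/L)^2-1=O(r/L),\qquad D=4Q(L+r)^2/\kappa.$$
Apply Proposition 3 with $j=0$, radius $D+r$, and an error $\varepsilon\le1/Q$ specified below.

For each $x$, choose $C_x\in\mathcal F_0$ whose ε-neighbourhood contains $\Phi(B(x,D+r))$. Identify $C_x$ with a convex subset of $\mathbb R^n$. For $u\in B(x,D+r)$, let $\varphi_x(u)$ be the nearest point of $C_x$ to $\Phi u$. Then $|\varphi_x(u)-\varphi_x(v)|\le2\rho(u,v)$. Define a convex body in $\mathbb R^n$ by
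$$\Omega_x=\Big\{\sum_u\alpha_u\varphi_x(u):\ \alpha\in\operatorname{Prob}(B(x,D)),\ \sum_u\alpha_u\rho(x,u)^2\le L^2\Big\}+\mathbb B(1/Q).$$
Its diameter is $O(L)$. Let $z_x$ be its centroid. Choose an ellipsoid $E_x$ centred at the origin with
$$z_x+E_x\subset\Omega_x\subset z_x+O(1)E_x.$$
Such an ellipsoid exists by John's theorem and Minkowski's inclusion $z_x-\Omega_x\subset n(\Omega_x-z_x)$.

**Neighbouring bodies are close.** Let $\rho(x,x')\le r$. On $B(x,D)\cup B(x',D)$, the maps $\varphi_x$ and $\varphi_{x'}$ are $2\varepsilon$-close in $Y$. So these two Euclidean configurations have nearly equal distance matrices. Their size and diameter are bounded independently of ε. By compactness, if ε is small enough, an isometry of $\mathbb R^n$ matches them to within $\kappa/2Q$. For this comparison, change the coordinates on $C_{x'}$ by that isometry. We claim that
$$\Omega_{x'}\subset\varphi_x(x)+(1+\kappa)\big(\Omega_x-\varphi_x(x)\big).\tag{9}$$

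Let α be admissible in the definition of $\Omega_{x'}$. Replacing $\varphi_{x'}$ by $\varphi_x$ moves its barycentre by at most $\kappa/2Q$. We have $\sum\alpha_u\rho(x,u)^2\le(L+r)^2$. So transferring the mass outside $B(x,D)$ to $x$ moves the barycentre by at most a further $2(L+r)^2/D=\kappa/2Q$. If $\alpha'$ is the resulting vector, then $(\alpha'+\kappa1_x)/(1+\kappa)$ is admissible for $x$. The total error $\kappa/Q$ is absorbed by dilating $\mathbb B(1/Q)$. This proves (9).

The same inclusion holds with $x$ and $x'$ exchanged. Comparing volumes, the uniform probability measures on the two bodies differ by $O(\kappa)$ in total variation. Both are supported in $z_x+O(1)E_x$. Hence
$$z_{x'}-z_x\in O(r/L)\,E_x,\qquad E_{x'}\subset O(1)E_x.\tag{10}$$
In particular, $|z_{x'}-z_x|=O(r)$.

**Choosing a gap.** The $n$ semiaxis lengths of $E_x$ miss one of the $n+1$ intervals $[Q^{2i},Q^{2i+2})$, $0\le i\le n$. Put $x$ in $A_i$ for the first such $i$. Let $V_x$ be the span of the semiaxes of length at least $Q^{2i+2}$. Then $E_x$ contains $V_x\cap\mathbb B(Q^{2i+2})$ and lies within $Q^{2i}$ of $V_x$. Define the disc
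$$\Delta_x=z_x+\big(V_x\cap\mathbb B(Q)\big)\subset\Omega_x.$$

Suppose $x,x'\in A_i$ and $\rho(x,x')\le r$. By (10), $\Delta_{x'}\subset z_x+O(rQ^{-2i-1})E_x$. Thus
$$\Delta_{x'}\text{ lies within }O(r/Q)\text{ of }z_x+V_x,\tag{11}$$
and likewise with $x$ and $x'$ exchanged.

**Returning to $Y$.** Let $\iota_x:\mathbb R^n\to C_x\subset Y$ be the nearest-point projection. It distorts distances on $\Omega_x$ by at most $2/Q$. By convexity of the metric, corresponding convex combinations of the points $\varphi_x(u)$ and $\varphi_{x'}(u)$ are $2\varepsilon$-close in $Y$. Consequently
$$d(\iota_xa,\iota_{x'}a)=O(1/Q)\qquad(a\in\Omega_{x'}).\tag{12}$$

Fix $\ell$ much larger than $r$. By cocompactness and Arzelà–Ascoli, the following holds for all $x$ once $Q$ is large enough. There is an isometric embedding $z_x+V_x\to Y$ that agrees with $\iota_x$ to within $1/\ell$ on the $\ell$-ball about $z_x$ in $z_x+V_x$. Let $F_x$ be its image, and let $p_x$ be the image of $z_x$.

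By (10) and (12), $d(p_x,p_{x'})=O(r)$. By (11) and (12), for large $Q$, every point of $F_{x'}$ within $\ell/2$ of $p_{x'}$ is within $3/\ell$ of $F_x$, and symmetrically. So $|d(y,F_x)-d(y,F_{x'})|\le3/\ell$ whenever $d(y,p_x)\le\ell/5$. The remaining points $y$ contribute an amount to (8) that is exponentially small in $\ell$. Taking $\ell$ large gives $\tau(x,x')\le\eta$. ∎

**Lemma 5.** *Give the set of flats the metric*
$$\sup_y|d(y,F)-d(y,F')|\,e^{-d(y,o)}.$$
*The flats meeting a given compact subset of $Y$ form a compact space of covering dimension at most $n(n+1)$.*

*Proof.* By Arzelà–Ascoli, those of each dimension $l$ form a compact set. It suffices to bound the dimension near a given $l$-flat $F_0$.

Choose an isometry $\alpha:\mathbb R^l\to F_0$ and a simplex $v_0,\dots,v_l$ with $0$ in its interior. For $F$ in a small compact neighbourhood of $F_0$, let $\alpha_F:\mathbb R^l\to F$ be the affine map sending $v_i$ to the projection of $\alpha(v_i)$ onto $F$. These maps are uniformly bi-Lipschitz bijections and depend continuously on $F$. Consider
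$$F\longmapsto\big(\alpha_F(tv_0),\dots,\alpha_F(tv_l)\big)\in Y^{l+1}.$$
Two flats with the same image share the large simplex spanned by these points. So the diameters of the fibres tend to zero uniformly as $t\to\infty$. A compact metric space admitting maps with arbitrarily small fibres to a metric space of dimension at most $n(l+1)$ has dimension at most $n(l+1)$. ∎

**Proof of Theorem C(i).** Put $N=n(n+1)+1$. Choose $K$ so that $\mathbb B(4)\subset\mathbb R^n$ is covered by $K$ sets of diameter at most $1/2$. Given $r\ge1$, put $R=2C_0r+10$. This fixes $m$, λ and $M$.

By Lemma 5 and the coloured form of covering dimension, each compact space of flats has arbitrarily fine finite closed covers that split into $N$ families of pairwise disjoint sets. After an isometry of $Y$, the base points belonging to any one cell lie in a fixed compact set. There τ is comparable to the metric of Lemma 5, with constants depending only on $Y$ and $R$.

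So for every $b>0$ there is $a(b)\in(0,b]$ with the following property. *For every assignment of pointed flats*, each cell splits into pieces of $N$ types and of τ-diameter at most $b$, with distinct pieces of the same type more than $a(b)$ apart.

Put $a_0=1$, and recursively $b_{i+1}=a_i/M$ and $a_{i+1}=a(b_{i+1})$. Only now apply Proposition 4, with radius $2r$ and $\eta=b_{m+1}$. On each of its $n+1$ parts, conditions (a) and (b) of Lemma 1 hold at radius $2r$, with $\Phi x=p_x$.

For (c), note that $\tau(x,y)\le1$ implies $d(p_y,F_x)\le1$. Project $K+1$ such points $p_y$ to $F_x$. The projections lie within $4R$ of $p_x$, so two of them are within $R/2$ of each other. The two original points are then within $R/2+2\le R$.

Apply Lemma 1 to each part. The intersection of an $r$-ball with a part lies in a $2r$-ball centred in that part. So $k=(n+1)NK$ works. ∎

## 5. Hierarchically hyperbolic groups

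Let Γ be hierarchically hyperbolic, with coarse median $\mathbf m$ and intervals $[a,b]=\mathbf m(a,b,\Gamma)$. We use only the following facts. In this section, $O(1)$ depends only on Γ and its hierarchical structure.

* **(H1)** Γ has finite asymptotic dimension [BHS1].
* **(H2)** Γ has an invariant metric σ, quasi-isometric to a word metric, of the form $\sigma(a,b)=\sup_\varphi|\varphi(a)-\varphi(b)|$. The functions $\varphi:\Gamma\to\mathbb R$ in the supremum preserve medians up to $O(1)$. The space $(\Gamma,\sigma)$ is coarsely dense in its injective hull $Y$, and its balls are uniformly coarsely median-convex [HHP].
* **(H3)** Consequently, each σ-ball contains a *gate* $z$ satisfying $\sigma(z,\mathbf m(1,z,b))=O(1)$ for all $b$ in that ball [RST, §5; BHS2, §5].
* **(H4)** Intervals embed quasi-isometrically in a fixed Euclidean space, with uniform constants. Indeed, they are uniformly quasi-isometric to intervals in CAT(0) cube complexes of bounded dimension [BHS3, Theorem 2.1]. An interval in such a complex embeds in the integer lattice of the same dimension [BCGNW].

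The space $Y$ is complete and geodesic, and it is a 1-Lipschitz retract of any metric space containing it. Lang [Lan, §3] constructs an equivariant 1-Lipschitz retraction onto the injective hull. Applying it to averages of the functions $d(y,\cdot)$ gives an equivariant barycentre map on finitely supported probability measures. This map sends the point mass $1_y$ to $y$ and satisfies
$$d(\operatorname{bar}\alpha,\operatorname{bar}\beta)\le\sup_{z\in Y}\Big|\sum_y\big(\alpha(y)-\beta(y)\big)\,d(y,z)\Big|.\tag{13}$$

The next lemma adapts the idea of Špakula–Wright [ŠW] of pushing a ball into an interval.

**Lemma 6.** *There is $K$ such that, for all large $R$, some 1-Lipschitz map $S:Y\to Y$ of bounded displacement sends every $5R$-ball into a union of $K$ sets of diameter at most $R/2$.*

*Proof.* For $a\in\Gamma$, let $S_0a$ be the gate of the σ-ball of radius $6R$ about $a$. Let φ be as in (H2), and let $I_a\subset\mathbb R$ be the interval spanned by the φ-image of this ball. By (H3), $\varphi(S_0a)$ is within $O(1)$ of the point of $I_a$ nearest to $\varphi(1)$.

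Since Γ is coarsely dense in a geodesic space, the balls about $a$ and $a'$ are at Hausdorff distance at most $\sigma(a,a')+O(1)$. So are $I_a$ and $I_{a'}$. Taking the supremum over φ gives
$$\sigma(S_0a,S_0a')\le\sigma(a,a')+O(1).$$

If $\sigma(a,a')\le6R$, then $S_0a'$ is within $O(1)$ of $[1,a]$ by (H3), and it is within $12R$ of $a$. By (H4), for large $R$ these points are covered by $K$ sets of diameter $R/4$, with $K$ independent of $R$ and $a$.

Extend $S_0$ to $Y$ using nearest points of Γ. Then $d(S_0y,S_0y')\le d(y,y')+C$ for some positive $C=O(1)$. Take a second copy of $Y$, and join each of its points $y$ to $S_0y$ in the first copy by an edge of length $C$. The first copy embeds isometrically in the resulting space, so it is a 1-Lipschitz retract. Restricting the retraction to the second copy gives a 1-Lipschitz map $S$ within $C$ of $S_0$. For large $R$, this map has the required properties. ∎

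**Proof of Theorem C(ii).** Given $r\ge1$, take $R\ge r+4$ large enough for Lemma 6 and for the number $m$ of §2 to exist. Let $t>0$ bound the displacement of $S$. Use $\tau=\rho$, $\lambda=2$ and $N=\operatorname{asdim}\Gamma+1$.

Put $b_{m+1}=r$. Working downwards, put $a_i=Mb_{i+1}$, and for $i\ge1$ use (H1) to choose $b_i\ge a_i$ so that (b) holds. Put $D=a_0$. It remains to construct Φ satisfying (a) and (c).

Let $T$ be large. Choose simple $\mu_x$ with $\|\mu_x-\mu_u\|_1\le1/(2Tt)$ for $u\in B(x,D)$. Let $S_c$ be the map $S$ read in the chart at $c$. The map
$$y\longmapsto\operatorname{bar}\Big(\tfrac1T1_{o_u}+\big(1-\tfrac1T\big)\sum_c\mu_x(c)1_{S_cy}\Big)$$
is a $(1-1/T)$-contraction by (13). Let $p(x,u)$ be its fixed point, and put $\Phi u=p(u,u)$.

Fix $x$, and write $p_u=p(x,u)$ for $u\in B(x,D)$. Replacing $\mu_x$ by $\mu_u$ changes the contraction by at most $1/2T$ at each point. Hence $d(p_u,\Phi u)\le1/2$. Moreover,
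$$d(p_u,p_v)\le\tfrac1T\rho(u,v)+\big(1-\tfrac1T\big)\sum_c\mu_x(c)\,d(S_cp_u,S_cp_v).$$
This gives $d(p_u,p_v)\le\rho(u,v)$, and hence (a). It also gives
$$\sum_c\mu_x(c)\big(d(p_u,p_v)-d(S_cp_u,S_cp_v)\big)\le2D/T,$$
where every term is nonnegative.

Take $T\ge2D\sup_x|B(x,D)|^2$. Summing over $u,v$ shows that some $S_c$ shrinks every distance $d(p_u,p_v)$ by at most 1. By Lemma 6, among any $K+1$ points $u\in B(x,D)$ with $\delta(x,u)\le4R$, two satisfy $\delta(u,v)\le R/2+2\le R$. This is (c), and Lemma 1 completes the proof. ∎

## 6. Stabilizers and the remaining proofs

**Lemma 7.** *Let Γ belong to one of the three classes in Theorem A, and let $H\le\Gamma$ be amenable. Then $H$ is finitely generated, and $N_\Gamma(H)/H$ belongs to the same class.*

*Proof.* Put $\Lambda=N_\Gamma(H)$.

**Hyperbolic groups.** If $H$ is infinite, then it is virtually cyclic and has finite index in Λ. If $H$ is finite, its centralizer is quasiconvex [BH, III.Γ.4] and has finite index in Λ. In both cases $\Lambda/H$ is hyperbolic.

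**CAT(0) groups.** By [AB, Corollary B] and [BH, II.7.6], $H$ is finitely generated and virtually abelian. Choose a characteristic subgroup $H_0\cong\mathbb Z^l$ of finite index. By the flat torus theorem [BH, II.7.1], its minimal set splits as $Y'\times\mathbb R^l$, and Λ preserves the splitting. The group $H_0$ acts trivially on $Y'$ and cocompactly on $\mathbb R^l$.

The fixed set $Y_H\subset Y'$ of the finite group $H/H_0$ is nonempty, closed and convex. The group $\Lambda/H$ acts properly on it, because Λ acts properly on the product and $H_0$ acts cocompactly on $\mathbb R^l$.

For cocompactness, take any sequence $y_i\in Y_H\times\{0\}$, and choose $\gamma_i\in\Gamma$ with $\gamma_i^{-1}y_i$ bounded. Each of finitely many generators $h$ of $H$ has bounded displacement on $Y_H\times\{0\}$. So, along a subsequence, each $\gamma_i^{-1}h\gamma_i$ is constant. After reindexing, the elements $\gamma_1\gamma_i^{-1}$ centralize $H$ and move the $y_i$ into a bounded set. Thus $\Lambda/H$ acts cocompactly on $Y_H$.

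**Linear groups.** Call this class $\mathcal L$. It is closed under subgroups and under extensions with finite kernel. By inducing representations, it is also closed under finite-index overgroups.

By the Tits alternative and Mostow's theorem that discrete solvable linear groups are polycyclic [Rag, Chapter III], $H$ is virtually polycyclic. By induction along a characteristic series, it suffices to prove the following. If $\Lambda\subset GL_d(\mathbb R)$ is discrete and $H$ is a finite or abelian normal subgroup, then $\Lambda/H\in\mathcal L$.

Let $G$ be the real Zariski closure of Λ. By Chevalley's theorem, the quotient of $G$ by a normal real algebraic subgroup embeds as a closed subgroup of some $GL_{d'}(\mathbb R)$. This settles the case of finite $H$.

If $H$ is abelian, Jordan decomposition writes its Zariski closure as $T\times S\times U$. Here $T$ is compact, $S$ is diagonalizable with positive eigenvalues, and $U$ is unipotent. All three are normal in $G$. Let $W$ be the linear span of the projection of $H$ to the vector group $S\times U$. The group Λ normalizes the Lie algebra of $W$, so $G$ does too. Since $H$ is cocompact in $TW$, the map $\Lambda/H\to G/TW$ has finite kernel and discrete image. It remains to embed the identity component of $G/TW$, which has finite index, as a closed linear group.

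The identity component $G^\circ$ preserves each weight space of $S$. Taking $\log|\det|$ on these spaces gives a homomorphism from $G^\circ$ to a vector space. It is injective on $S$ and trivial on $U$ and on $T\cap G^\circ$. Compose it with a linear projection onto the image of $W$, and call the result χ. Then
$$G^\circ=W\ker\chi,\qquad\ker\chi\cap TW=G^\circ\cap T(W\cap U).$$
So $G^\circ/(G^\circ\cap TW)$ is isomorphic to a closed subgroup of $G/T(W\cap U)$. The subgroup $T(W\cap U)$ is normal and real algebraic, so Chevalley's theorem applies again. ∎

We use the following union theorem [CJMST, Theorem 7.3]. Let $\rho_1\ge\rho_2\ge\cdots$ be Borel extended metrics with finite balls, each of finite Borel asymptotic dimension. Then the relation "$\rho_i(x,y)<\infty$ for some $i$" is hyperfinite.

Suppose $X$ is an increasing union of uniformly amenable sets $X_i$. Let $\rho_i$ equal ρ on $X_i\times X_i$, and let it be infinite on all other pairs of distinct points. Theorem C then gives:

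(∗∗) For Γ as in Theorem C, a free Borel action is hyperfinite whenever the space is an increasing union of uniformly amenable Borel sets.

**Proof of Theorem A.** All stabilizers are amenable. By Lemma 7, only countably many subgroups $H$ occur as stabilizers. Let $X_H$ be the Borel set of points with stabilizer exactly $H$. The orbit relation restricted to $X_H$ is induced by a free action of $N_\Gamma(H)/H$. By Lemma 7, this group satisfies the hypotheses of Theorem C. In the linear case, it acts properly on the homogeneous CAT(0) space $GL_d(\mathbb R)/O(d)$ for some $d$.

Let $A$ be the intersection of $X_H$ with a compact set. We check that $A$ is uniformly amenable. Take ν as in the definition of topological amenability. By compactness, after a small perturbation, all $\nu(x)$ with $x\in A$ are supported in one finite set $S$.

Push $\nu(x)$ forward by $g\mapsto g^{-1}x$. Then push it forward by the map $S^{-1}A\to A$ that sends $y$ to $sy$, for the first $s\in S$ with $sy\in A$. Push-forwards do not increase $\ell^1$-distances, so the resulting measures $\mu_x$ vary as slowly as required. They are supported in $SS^{-1}x\cap A$. Any element of Γ carrying one point of $X_H$ to another normalizes $H$. So these supports are uniformly bounded for the action of $N_\Gamma(H)/H$.

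By σ-compactness and (∗∗), the orbit relation is hyperfinite on $X_H$. Hyperfiniteness passes from a Borel set to its saturation, and to countable unions of invariant Borel sets [JKL, Proposition 1.3]. The sets $\Gamma X_H$ cover $X$, so the theorem follows. ∎

**Proof of Corollary D.** Part 1 is the preceding argument with $H=1$.

For part 2, take $A=X$. The measures $\mu_x$ and the auxiliary colourings of §2 can be chosen locally constant. Then all our simple assignments are locally constant, including the final partition. Apply Theorem C at radius $kr$. For $0\le i<k$, let $U_i$ be the clopen set of points $x$ for which $B(x,ir)$ and $B(x,(i+1)r)$ meet the same classes. These sets cover $X$. The collection of classes met is constant along any chain in $U_i$ with steps at most $r$. So such chains have uniformly bounded diameter, and the dynamic asymptotic dimension is less than $k$.

For part 3, exactness is equivalent to property A, which follows from finite asymptotic dimension [HR; BO, Chapter 5]. Conversely, property A says that $A=X=\Gamma$, with the translation action, is uniformly amenable. Theorem C then gives $\operatorname{asdim}\Gamma<k$. ∎
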